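\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\alb}{\mathrm{alb}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\sC}{\mathscr C}
\newcommand{\sH}{\mathscr H}
\newcommand{\sU}{\mathscr U}
\newcommand{\sV}{\mathscr V}
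\newcommand{\cE}{(\mathrm E)}
\newcommand{\etabar}{{\bar\eta}}
\renewcommand{\phi}{\varphi}

\title[The fibration method with irregular fibers]{The fibration method for zero-cycles\\ with irregular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harpaz and Wittenberg showed that the conjecture of Colliot-Th\'el\`ene,
Sansuc, Kato and Saito on zero-cycles over number fields passes from the fibers
of a rationally connected fibration over the projective line to its total
space. We extend this theorem to fibers of arbitrary geometric genus and
irregularity, provided that their Albanese variety is constant, their
N\'eron--Severi group is torsion-free and no fiber is multiple. When the image
of the Albanese morphism has dimension at least~$2$, we also assume the
conjecture for the Albanese torsor and the existence of points at the real
places.
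\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, proper, geometrically irreducible variety over a number
field~$k$. For a place $v$ of $k$, put $X_v=X\otimes_kk_v$. Let $\CH_{0,v}(X)$
be the group $\CH_0(X_v)$ if $v$ is finite, and its quotient by the norms from
$\bar k_v$ if $v$ is infinite. Put $\CH_{0,\A}(X)=\prod_v\CH_{0,v}(X)$.
Evaluating Brauer classes on local zero-cycles and adding the invariants gives
a complex
\begin{equation}\label{eq:E}
\widehat{\CH_0(X)}\longrightarrow\widehat{\CH_{0,\A}(X)}\longrightarrow
\mathrm{Hom}(\Br(X),\Q/\Z),
\end{equation}
where $\widehat M=\varprojlim M/nM$. Colliot-Th\'el\`ene, Sansuc, Kato and
Saito made the following prediction.

\begin{conj}[\cite{cts}, \cite{ks86}, \cite{ct95}]\label{conj}
The complex~\eqref{eq:E} is exact.
\end{conj}

When this is so, we say that $X$ \emph{satisfies} $\cE$. By a theorem of
Saito~\cite{saito}, a curve satisfies $\cE$ if the Tate--Shafarevich group of
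its Jacobian has no nonzero divisible subgroup (see
\cite[Remarques~1.1~(iv)]{wit}).

In higher dimension, the main tool is the fibration method, which for
zero-cycles goes back to Salberger~\cite{sal}. Harpaz and Wittenberg
\cite[Theorem~1.3]{hw} proved that if $f:X\to\PP^1_k$ has a rationally
connected geometric generic fiber $X_\etabar$ and its smooth closed fibers
satisfy $\cE$, then $X$ satisfies $\cE$. The most general form of their result
\cite[Theorem~8.3]{hw} requires that $H^1(X_\etabar,\Q/\Z)$ vanish and that the
Chow group of zero-cycles of degree~$0$ of $X_\etabar$ vanish over all
algebraically closed fields. The fibers then carry no global differential form
of positive degree.

We remove the condition on Chow groups and allow the first cohomology group of
the fibers to be nonzero, as long as it comes from the Albanese variety
of~$X$. Write $q(V)=\dim H^1(V,\mathscr O_V)$ for the irregularity of~$V$.

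\begin{thm}\label{th:main}
Let $X$ be a smooth, proper, geometrically irreducible variety over a number
field $k$. Let $f:X\to\PP^1_k$ be a morphism with geometrically irreducible
generic fiber $X_\eta$, such that
\begin{enumerate}
\item[(i)] $f$ has no multiple fiber;
\item[(ii)] the N\'eron--Severi group of $X_\etabar$ is torsion-free;
\item[(iii)] $q(X_\eta)=q(X)$.
\end{enumerate}
Suppose that the smooth fibers of $f$ above the closed points of a Hilbert
subset of $\PP^1_k$ satisfy $\cE$. Then $X$ satisfies $\cE$ in each of the
following cases:
\begin{enumerate}
\item[(a)] the image of the Albanese morphism of $X$ has dimension at most $1$;
\item[(b)] the Albanese morphism of $X$ factors through a smooth, proper,
geometrically irreducible variety which satisfies $\cE$, and
$X(k_v)\neq\varnothing$ for every real place~$v$.
\end{enumerate}
\end{thm}

Here are some comments on the scope of this statement.
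\begin{enumerate}
\item The fibrations over $\PP^1_k$ treated in \cite[Theorem~1.3,
Theorem~8.3~(1)]{hw} satisfy (i)--(iii) and (a), with $q=0$ (see
\cite[Lemma~8.6]{hw} for~(i)).
\item Nothing is assumed about $H^i(X_\eta,\mathscr O)$ for $i\geq2$, or about
the finiteness of transcendental Brauer groups. The fibers may be of general
type. By the weak Lefschetz theorem, (i)--(iii) hold for every Lefschetz pencil
on a variety of dimension at least~$3$ with torsion-free geometric
N\'eron--Severi group.
\item In case~(a), the irregularity is arbitrary and $\cE$ for the fibers is
the only arithmetic hypothesis. An example is a double cover of
$\PP^1\times C\times\PP^1$ branched along a general, sufficiently ample
divisor, with $C$ a curve of any genus and $f$ the first projection.
\item In case~(b), the intermediate variety may be the Albanese torsor itself.
The condition at the real places is automatic if $X$ has a zero-cycle of
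degree~$1$ over each $k_v$. It is thus no restriction when one asks for a
global zero-cycle of degree~$1$.
\end{enumerate}

One would like the same conclusion with no hypothesis other than $\cE$ for the
fibers. Applied to Lefschetz pencils, such a statement would reduce
Conjecture~\ref{conj} to the case of curves. We do not prove it: our method
says nothing when the Albanese variety of the fibers varies. We also point out
that $\cE$ remains open for most of the fibers which Theorem~\ref{th:main}
newly allows.

\medskip
Several authors have gone beyond the setting of~\cite{hw}.
Ieronymou~\cite{ier} studied the existence of zero-cycles of a given degree on
certain fibrations over $\PP^1_k$ whose generic fiber may have an infinite
geometric Brauer group, under assumptions on the rational points of the fibers.
Liang considered rationally connected bases~\cite{lia1} and
products~\cite{lia2}. For irregular fibers, Swinnerton-Dyer's method applies to
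special families in which Selmer groups can be controlled. In this way,
Colliot-Th\'el\`ene, Scavia and Skorobogatov~\cite{css} found zero-cycles of
degree~$1$ on certain surfaces $y^2=f_1(x_1)f_2(x_2)$, assuming the finiteness
of Tate--Shafarevich groups.

The difficulty with irregular fibers is the following. The Brauer group of a
closed fiber $X_c$ receives a contribution from the Tate--Shafarevich group of
its Picard variety over $k(c)$, and no way is known to control this group by
the choice of~$c$. Such classes are harmless, however, for an adelic zero-cycle
whose Albanese image is a rational point. We therefore choose this point first
and $c$ second. To do so, we replace $X$ with a variety $P$ of zero-cycles on
the fibers of $f$. It maps to $\PP^1\times A$, where $A$ is the variety through
which the Albanese morphism factors. Like the generalised Kummer varieties
of~\cite{bea}, the fibers of this map have no first cohomology. We apply the
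fibration method to $P_a\to\PP^1_{k(a)}$ for closed points $a\in A$, and then
to $P\to A$. Both steps rest on the existence theorem of Harpaz and Wittenberg.

The second step has a base of arbitrary dimension, which raises two problems.
Local rational equivalences on $A$ have to be realised on a single global
curve. Moreover, Brauer classes of the closed fibers need not come from the
generic fiber, as Uematsu~\cite{uem} observed for diagonal cubic surfaces. We
show that the classes which we need do come from it, by restricting them to the
part of $P$ lying over one rational fiber of~$f$.

\medskip
In \S\ref{sec:laws}, we put $\cE$ in a dual form, which behaves well under
correspondences and field extensions. In \S\ref{sec:spec}, we show that
finitely many Brauer classes suffice for a family of varieties without first
cohomology. Such families are then studied over a curve in \S\ref{sec:curve}
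and over a base of any dimension in \S\ref{sec:higher}. The variety $P$ is
constructed in \S\ref{sec:P}, and Theorem~\ref{th:main} is proved in
\S\ref{sec:proof}.

\medskip
\emph{Notation and conventions.}
Cohomology is \'etale cohomology. Once a prime $\ell$ is fixed, we put
$\Lambda=\Q_\ell/\Z_\ell(1)$. For a smooth variety $V$, the group
$H^2(V,\Lambda)$ surjects onto $\Br(V)\{\ell\}$ with kernel
$\Pic(V)\otimes\Q_\ell/\Z_\ell$. The \emph{geometric image} of a class is its
pull-back to the algebraic closure of the base field. A fiber is
\emph{multiple} if the multiplicities of its components have a common
divisor~$>1$. If $K$ is a finite extension of the base field and $p\in V(K)$,
we write $[p]$ for the zero-cycle $p_*[\Spec(K)]$.

A \emph{Hilbert subset} of an irreducible variety $Y$ is defined by finitely
many irreducible finite \'etale covers of a dense open subset. It consists of
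the points of this subset, rational or not, above which all the covers have
irreducible fibers. Let $h:V\to Y$ be a dominant morphism. An \emph{admissible
set} for $h$ is defined by a Hilbert subset $H\subseteq Y$, a set $\Sigma$ of
real places and nonempty open subsets $\sU_v\subseteq V(k_v)$ for
$v\in\Sigma$. It consists of the closed points of $H$ which have a $k_v$-point
in $h(\sU_v)$ for every $v\in\Sigma$.

On a smooth projective variety over $k_v$, the class of an effective zero-cycle
in $\CH_0/n$ is a locally constant function of the cycle
\cite[Lemme~1.8]{wit}. On a smooth variety, any zero-cycle is rationally
equivalent to one supported on a given dense open subset. We use these two
facts without further mention.

\section{Reciprocity laws}\label{sec:laws}

Let $V$ be a smooth, projective, geometrically irreducible variety over a
number field~$k$.

\begin{defn}
A \emph{law} on $V$ is a family $\phi=(\phi_v)$ of homomorphisms
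$\CH_{0,v}(V)\to\Q/\Z$ of finite order, almost all zero, whose sum vanishes on
$\CH_0(V)$. Its \emph{support} is the set of $v$ with $\phi_v\neq0$. A class
$\beta$ in $\Br(V)$ or in $H^2(V,\Lambda)$ induces a law $[\beta]$. Laws of
this form are called \emph{Brauer laws}.
\end{defn}

Let $V'$ be smooth and projective over a finite extension $k'$ of $k$. A
$k$-morphism $V'\to V$ pulls laws back: the component at a place $w$ of $k'$
above $v$ is the composite of $\phi_v$ with $\CH_0(V'_w)\to\CH_0(V_v)$. The
same goes for correspondences, and in particular for rational maps. By the
projection formula, the pull-back of $[\beta]$ is induced by the pull-back
of~$\beta$.

\begin{prop}\label{prop:laws}
The variety $V$ satisfies $\cE$ if and only if every law on $V$ is a Brauer
law.
\end{prop}

\begin{proof}
Both conditions can be checked one prime $\ell$ at a time. Let $G_v$ be the
$\ell$-adic completion of $\CH_{0,v}(V)$, let $G=\prod_vG_v$ and let
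$K\subseteq G$ be the subgroup orthogonal to $\Br(V)$. The image $M_v$ of $G_v$
in $\mathrm{Hom}(\Br(V_v)\{\ell\},\Q/\Z)$ is a finitely generated
$\Z_\ell$-module, because $H^2(V_v,\mu_\ell)$ is finite.

Assume $\cE$. An $\ell$-primary law $\phi$ then vanishes on $K$. In particular
each $\phi_v$ factors through $M_v$. Thus $\phi$ is a continuous character of
the compact group $\prod_vM_v$ which vanishes on the annihilator of
$\Br(V)\{\ell\}$. By Pontrjagin duality, it is a Brauer law.

Conversely, assume that all laws are Brauer laws. Since characters separate
the points of a $\Z/\ell^n$-module, we have:
\begin{itemize}
\item[$(*)$] for every $n$ and every finite set $S'$ of places, $K$ and
$\CH_0(V)$ have the same image in $\prod_{v\in S'}G_v/\ell^n$.
\end{itemize}
Let $S$ be a finite set of places, containing those above $\ell$ and $\infty$,
such that $V$ has a smooth projective model $\sV$ over the $S$-integers. Let
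$d=\dim V$. For $v\notin S$, specialisation and the cycle map identify $G_v$
with $H^{2d}(\sV\otimes\mathbf F_v,\Z_\ell(d))$, by \cite[Corollary~0.10]{ss}
and by unramified class field theory~\cite{ks83}. As $H^{2d}(\sV,\Z_\ell(d))$
is finitely generated, so is the image $N$ of $\CH_0(V)\otimes\Z_\ell$ in
$\prod_{v\notin S}G_v$. Hence $N$ is closed and the product topology induces
the $\ell$-adic topology on it. By~$(*)$, the group $K$ is contained in
$G'=\prod_{v\in S}G_v\times N$, and the image $I$ of $\CH_0(V)$ is dense in $K$
for the $\ell$-adic topology of~$G'$.

The module $G'/K$ is a quotient of $\prod_{v\in S}M_v\times N$, so its torsion
subgroup is killed by some $\ell^e$. Then $K\cap\ell^{e+1}G'\subseteq\ell K$,
whence $K=I+\ell K$. By iteration, any element of $K$ is the image of a series
$\sum_{j\geq0}\ell^jy_j$ with $y_j\in\CH_0(V)$.
\end{proof}

\section{Specialisation of the second cohomology group}\label{sec:spec}

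Fix a prime $\ell$. Let $h:V\to Y$ be a smooth projective morphism with
connected geometric fibers, where $Y$ is a smooth irreducible variety over a
number field. We put
\[
\sH(h)=H^0(Y,R^2h_*\Lambda).
\]
This $\Z_\ell$-module is of cofinite type. It does not change when $Y$ is
shrunk, so we use the same notation when $h$ is only generically smooth. For
each point $c\in Y$, evaluation at $c$ embeds $\sH(h)$ into
$H^2(V_{\bar c},\Lambda)^{\mathrm{Gal}(\bar c/c)}$. The next lemma is a variant
of Harari's specialisation theorem (see \cite[Proposition~4.1]{hw}), proved by
an argument of Serre.

\begin{lem}\label{lem:frattini}
This embedding is bijective for all $c$ in a Hilbert subset of $Y$.
\end{lem}

\begin{proof}
The group $\pi_1(Y)$ acts on $H^2(V_\etabar,\Lambda)$ through a compact
$\ell$-adic Lie group $\Pi$, whose Frattini subgroup is open
\cite[\S10.6]{serre}. If the corresponding cover of $Y$ has an irreducible
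fiber above $c$, then $\mathrm{Gal}(\bar c/c)$ surjects onto~$\Pi$.
\end{proof}

The Tate conjecture predicts that the divisible part of $\sH(h)$ is algebraic.
The following substitute is enough for us.

\begin{lem}\label{lem:div}
Let $F$ be a smooth, projective, geometrically irreducible variety over a
number field $L$, with $H^1(\bar F,\Q/\Z)=0$. If the geometric image of
$\xi\in H^2(F,\Lambda)$ lies in a divisible subgroup of
$H^2(\bar F,\Lambda)^{\mathrm{Gal}(\bar L/L)}$, the law $[\xi]$ is induced by
an element of $\Br(L)$.
\end{lem}

\begin{proof}
The geometric image of $\xi$ comes from a Galois invariant element of
$H^2(\bar F,\Q_\ell(1))$. Fix a closed point $x\in F$. The map
$H^3(L,\Q_\ell(1))\to H^3(F,\Q_\ell(1))$ is injective, as one sees by
restricting to $x$. Since $H^1(\bar F,\Q_\ell)=0$, the Hochschild--Serre
spectral sequence in continuous cohomology lifts our element to
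$\theta\in H^2(F,\Q_\ell(1))$. After subtracting a class of
$H^2(L,\Q_\ell(1))$, we may assume that $\theta$ pairs to zero with $x$. The
class $\xi$ differs from the image of $\theta$ by an element of $\Br(L)$. It is
therefore enough to show that $\theta$ pairs to zero, in
$H^2(L_w,\Q_\ell(1))$, with any zero-cycle $z$ of degree~$0$ on $F_w$. We may
assume that $w$ is finite and that $\dim F\geq1$.

Choose a smooth, projective, geometrically irreducible curve $Z\subseteq F_w$
containing the support of $z$, with Jacobian $J$. Subtracting a multiple of the
hyperplane class from $\theta$ does not change the pairing, so we may assume
that $\theta$ vanishes on $\bar Z$. Its restriction to $Z$ then defines
$\epsilon\in H^1(L_w,V_\ell J)$. Up to sign, the pairing of $\theta$ with $z$
is the cup product of $\epsilon$ with the Kummer class of $z$. This Kummer
class is zero if $w\nmid\ell$. Suppose $w\mid\ell$. Up to sign, $\epsilon$ is
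the boundary of the geometric image of $\theta$ in the exact sequence
\[
0\to H^1(\bar Z,\Q_\ell(1))\to H^2_c(\bar F\setminus\bar Z,\Q_\ell(1))\to
H^2(\bar F,\Q_\ell(1))\to H^2(\bar Z,\Q_\ell(1)).
\]
The group $H^2_c$ is a de Rham representation~\cite{kisin}, so
$\epsilon\in H^1_g$. Kummer classes lie in $H^1_e$, which is orthogonal to
$H^1_g$ \cite[Proposition~3.8, Example~3.11]{bk}.
\end{proof}

Let $\mathscr B\subseteq\sH(h)$ be a subgroup and $c$ a closed point of $Y$. We
say that a law on $V_c$ is \emph{of type} $\mathscr B$ if it is induced by a
class of $H^2(V_c,\Lambda)$ whose geometric image lies in~$\mathscr B$.

\begin{prop}\label{prop:finite}
Assume $H^1(V_\etabar,\Q/\Z)=0$. Suppose that each $\kappa\in\mathscr B$ is the
geometric image of a given class $\xi_\kappa\in H^2(V_\eta,\Lambda)$. After
shrinking $Y$, there is a finite subgroup $B\subset\Br(V)$, generated by the
images of some of the $\xi_\kappa$, such that any law of type $\mathscr B$ on a
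closed fiber $V_c$ is induced by an element of $B+\Br(k(c))$.
\end{prop}

\begin{proof}
Write $\mathscr B$ as the sum of a finite group $\mathscr B_0$ and of a
divisible group. Shrink $Y$ so that the $\xi_\kappa$ with
$\kappa\in\mathscr B_0$ extend to $V$, let $B$ be generated by their images,
and apply Lemma~\ref{lem:div} to~$V_c$.
\end{proof}

\section{Fibrations over a curve}\label{sec:curve}

In this section, $h:V\to C$ is a morphism of smooth, projective, geometrically
irreducible varieties over a number field $k$, and $C$ is a curve of genus~$g$.
We assume that the generic fiber is geometrically irreducible and that every
fiber has a component of multiplicity~$1$. Let $C^0\subseteq C$ be a dense open
subset over which $h$ is smooth, let $M=C\setminus C^0$ and $V^0=h^{-1}(C^0)$.
For a finite subgroup $B\subset\Br(V^0)$, put
\[
B'=(B+h^*\Br(k(C)))\cap\Br(V).
\]

We need three results from~\cite{hw}. First, $B'=B_0+h^*\Br(C)$ for some finite
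group $B_0$ \cite[Lemma~5.3]{hw}. Secondly, fix an integral model of $V^0$.
For $v$ outside a finite set $S(V^0)$, every class of degree $>2g$ in
$\Pic(C_v)$ is the image of an integral effective zero-cycle $z_v$ on $V^0_v$
such that $h_*z_v$ is reduced and avoids a prescribed finite set
\cite[Lemma~3.2]{hw}. The third is the existence theorem.

\begin{thm}[{\cite[Theorems~5.1 and~6.2]{hw}}]\label{th:hw}
Let $y\in\Pic(C)$ have degree at least $\deg(M)+2g+2$. For each $v$, let $z_v$
be an effective zero-cycle on $V^0_v$, integral for almost all $v$, such that
$h_*z_v$ is reduced and equal to $y$ in $\CH_{0,v}(C)$. Assume that $(z_v)$ is
orthogonal to $B'$. For real $v$, assume that $z_v$ is supported on a smooth,
proper, geometrically irreducible curve of genus $g_v$ in $V_v$, of degree
$d_v>0$ over $C_v$, with $\deg(y)\geq d_v\deg(M)+2g_v+2$.

Then any Hilbert subset of $C^0$ contains a closed point $c$ such that $V_c$
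has an adelic point orthogonal to $B$ whose associated zero-cycles $z'_v$ have
the following properties. At any given finite set of finite places, $z'_v$ is
arbitrarily close to $z_v$. For real $v$, the cycles $z_v$ and $z'_v$ have the
same number of points, modulo~$2$, in each connected component of $V^0(k_v)$.
\end{thm}

\begin{prop}\label{prop:curve}
Let $\phi$ be a law on $V$. Assume that for all $c\in C^0$ in some admissible
set, the restriction of $\phi$ to $V_c$ is induced by an element of
$B+\Br(k(c))$.
\begin{enumerate}
\item If $z\in\CH_{0,\A}(V)$ is orthogonal to $B'$ and $h_*z$ comes from
$\Pic(C)$, then $\phi(z)=0$.
\item There are $\beta\in B'$ and a law $\psi$ on $C$ such that
$\phi=[\beta]+h^*\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$, $\Sigma$, $(\sU_v)$ define the admissible set. Let $S$ be a finite set
containing $S(V^0)$, the infinite places, and the supports of $\phi$ and of
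$[\beta]$ for $\beta\in B_0$.

(1) We make $z$ effective as in \cite[Proposition~7.5]{hw}, with one extra
precaution at the places of $\Sigma$. Fix a closed point $x\in V^0$, points
$x_v\in\sU_v\cap V^0(k_v)$ for $v\in\Sigma$, and a finite morphism
$\pi:C\to\PP^1_k$ which is \'etale at the $h(x_v)$. For $v\in S$, choose a
cycle $z_v$ representing the component of $z$, and a smooth, proper,
geometrically irreducible curve $Z_v\subseteq V_v$ which dominates $C_v$ and
contains $x$, the support of $z_v$, and $x_v$ if $v\in\Sigma$. Any divisor of
large degree on $Z_v$ is linearly equivalent to an effective one whose image in
$C_v$ is reduced and avoids a given finite set
\cite[Lemmes~3.1 et~3.2]{ct00}.

Adding a large multiple of $x$ to $z$ affects neither the hypotheses nor
$\phi(z)$. We may thus assume that for $v\in S$, the cycle $z_v$ is effective,
is supported on $Z_v\cap V^0_v$, has reduced image, and contains $x_v$ if
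$v\in\Sigma$. We may also assume that $h_*z$ comes from a class $y$ which
satisfies the inequalities of Theorem~\ref{th:hw} with $\deg(M)$ replaced by
$\deg(M)+2|\Sigma|\deg(\pi)$.

For each $v\in\Sigma$, remove from $C^0$ the fibers of $\pi$ above two rational
points which are close to $\pi(h(x_v))$ at $v$ and lie on either side of it. We
choose these fibers disjoint from the divisors $h_*z_{v'}$ for $v'\in S$. In
this way, we arrange that the connected component $J_v$ of $h(x_v)$ in
$C^0(k_v)$ lies in $h(\sU_v)$ and contains no other point of $h_*z_v$. For
$v\notin S$, replace $z_v$ by a cycle given by \cite[Lemma~3.2]{hw}. Here we
use the new open subset $V^0$ at almost all places, and the old one, avoiding
the removed points, at the others. This changes neither $\phi(z)$ nor the
orthogonality to $B'$.

Theorem~\ref{th:hw} now yields $c\in H$ and $z'=(z'_v)$. By the parity
condition, $c$ has a $k_v$-point in $J_v$ for $v\in\Sigma$, so it belongs to
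the admissible set. Hence $\phi(z')=0$. On the other hand,
$\phi_v(z'_v)=\phi_v(z_v)$ for all $v$. This holds by approximation for finite
$v\in S$, and by the parity condition and \cite[Proposition~3.2]{cti} for
real~$v$. At the other places $\phi_v=0$.

(2) Consider the natural map
\[
\prod_{v\in S}\CH_{0,v}(V)\longrightarrow\mathrm{Hom}(B_0,\Q/\Z)\times
\mathrm{Coker}\Big(\Pic(C)\to\prod_{v\in S}\CH_{0,v}(C)\Big).
\]
As $\CH_0(V_v)\to\Pic(C_v)$ is onto for $v\notin S$, it follows from (1) that
$\phi$ vanishes on the kernel. So $\phi$ is the pull-back of a homomorphism
$(\beta,\psi)$ from the target to $\Q/\Z$. The homomorphism
$\psi\circ h_*=\phi-[\beta]$ has finite order, and the cokernel of $h_*$ is
killed by the degree of a multisection. Thus $\psi$ has finite order and is a
law.
\end{proof}

\begin{cor}\label{cor:curve}
Assume $H^1(V_\etabar,\Q/\Z)=0$. Let $\mathscr B\subseteq\sH(h)$ be a subgroup
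and let $\phi$ be an $\ell$-primary law on $V$ whose restriction to $V_c$ is of
type $\mathscr B$ for all $c$ in an admissible set. Then $\phi=[\xi]+h^*\psi$,
where $\psi$ is an $\ell$-primary law on $C$ and $\xi\in H^2(V,\Lambda)$ is a
class whose image in $\sH(h)$ lies in~$\mathscr B$.
\end{cor}

\begin{proof}
Since $H^3(k(C),\Lambda)=0$ \cite[Lemma~2.6]{ctp}, each $\kappa\in\mathscr B$
lifts to $\xi_\kappa\in H^2(V_\eta,\Lambda)$. Apply
Propositions~\ref{prop:finite} and~\ref{prop:curve}~(2) and take $\ell$-primary
parts. Lift the resulting $\beta$ to $\xi\in H^2(V,\Lambda)$. On $V_\eta$, the
class $\xi$ is the sum of a combination of the $\xi_\kappa$, of a class from
$k(C)$ and of an element of $\Pic(V_\eta)\otimes\Q_\ell/\Z_\ell$. The last term
extends to $\Pic(V)\otimes\Q_\ell/\Z_\ell$, and we subtract it from~$\xi$.
\end{proof}

\section{Fibrations over a base of any dimension}\label{sec:higher}

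Let $Y$ be a smooth, projective, geometrically irreducible variety of dimension
$r\geq1$ over a number field~$k$.

\subsection{Moving zero-cycles onto a curve}

\begin{lem}\label{lem:move}
Let $H\subseteq Y$ be a Hilbert subset, $S$ a nonempty finite set of places,
$N\geq1$ an integer and $y$ a zero-cycle on $Y$. For each $v\in S$, let
$p_{v,i}\in Y(K_{v,i})$ be finitely many points with values in finite
extensions of $k_v$. Let $m_{v,i}$ be integers, possibly zero, such that
$y_v=\sum_im_{v,i}[p_{v,i}]$ is rationally equivalent to $y$ on~$Y_v$.

Then there are a smooth, projective, geometrically irreducible curve $Z$ over
$k$, a morphism $\nu:Z\to Y$ which maps a Hilbert subset of $Z$ into $H$, a
class $y'\in\Pic(Z)$, and points $p'_{v,i}\in Z(K_{v,i})$ with $\nu(p'_{v,i})$
arbitrarily close to $p_{v,i}$, such that
\[
y'-\sum_im_{v,i}[p'_{v,i}]\in N\,\Pic(Z_v)\quad\text{for all }v\in S.
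\]
\end{lem}

\begin{proof}
\emph{Step 1.} Call a family of local zero-cycles indexed by $S$
\emph{approximable} if there are two sequences $y_j^+$, $y_j^-$ of effective
zero-cycles on $Y$, of constant degrees, which converge at each $v\in S$ to
limits whose difference is the given cycle. Convergence is understood in the
spaces $\Sym^d(Y)(k_v)$. We claim that $(y_v)_{v\in S}$ is approximable.

Approximable families form a group which contains the constant family $y$. So
it suffices to treat a family which is zero except at one place $v$, where it
is rationally equivalent to zero. This cycle has the form
$\lambda(0)-\lambda(1)$ for a morphism
$\lambda:\A^1_{k_v}\to\Sym^d(Y_v)$. Descend $\lambda$ to a finitely generated
$k$-subalgebra of $k_v$, with spectrum $R$, and let $\tau\in R(k_v)$ be the
tautological point. After localising, we may assume that $R$ is finite \'etale,
of degree $e$, over an open subset $R_0$ of an affine space over~$k$.

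The Weil restriction $R'$ of $\A^1_R$ to $R_0$ is a vector bundle over $R_0$,
so it satisfies weak approximation. Summing $\lambda$ over the fibers of
$R\to R_0$ defines a morphism $\lambda':R'\to\Sym^{de}(Y)$. Above the image of
$\tau$ in $R_0$, choose two points $u_v,u'_v\in R'(k_v)$ whose coordinates at
$\tau$ are $0$ and $1$ and whose other coordinates agree. Then
$\lambda'(u_v)-\lambda'(u'_v)=\lambda(0)-\lambda(1)$. At each of the other
places of $S$, choose two equal points of $R'$. Weak approximation on
$R'\times R'$ proves the claim.

\emph{Step 2.} Write $y_j^\pm$ as the cycle of a morphism
$\Spec(E_j^\pm)\to Y$, where $E_j^\pm$ is an \'etale $k$-algebra. There are
only finitely many \'etale $k_v$-algebras of a given degree, and $Y$ is proper.
Passing to a subsequence, we may identify $E_j^\pm\otimes_kk_v$ with a fixed
algebra $E_v^\pm$ and assume that these morphisms converge. Put
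$E_j=E_j^+\times E_j^-$ and $E_v=E_v^+\times E_v^-$. Denote the morphisms by
$\rho_j\in Y(E_j)$ and their limits by $\rho_v\in Y(E_v)$.

Let $Y'=Y\times\PP^1$ and let $s_v$ generate the $k_v$-algebra $E_v$. For
$\epsilon\in k_v^*$, the morphism $(\rho_v,\epsilon s_v):\Spec(E_v)\to Y'_v$ is
a closed immersion. Above a closed point $p$ of $Y_v$, its image is cut out by
the characteristic polynomial of $\epsilon s_v$ over $k_v(p)$. As
$\epsilon\to0$, this image therefore converges in the Hilbert scheme to a
curvilinear subscheme $\Theta_v$ supported on $Y_v\times\{0\}$. Likewise, the
images of $\Spec(E_v^\pm)$ converge to subschemes
$\Theta_v^\pm\subseteq\Theta_v$, and
$[\Theta_v^+]-[\Theta_v^-]=y_v\times\{0\}$.

Take $\epsilon$ small, then $j$ large, then $s\in E_j$ close to $\epsilon s_v$
for all $v\in S$. The morphism $(\rho_j,s)$ gives a subscheme
$\Theta=\Theta^+\sqcup\Theta^-$ of $Y'$, defined over $k$, such that $\Theta$
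and $\Theta^\pm$ are as close as we wish to $\Theta_v$ and $\Theta_v^\pm$ for
all $v\in S$.

\emph{Step 3.} Embed $Y'$ in a projective space and fix a large integer $\mu$.
The forms of degree $\mu$ vanishing on a subscheme of the same length as
$\Theta$ then form a vector bundle over the Hilbert scheme. As $\Theta_v$ is
curvilinear, Bertini's theorem provides $r$ forms of degree $\mu$ over $k_v$
which cut out on $Y'_v$ a smooth curve $D_v$ containing $\Theta_v$ and the
points $(p_{v,i},0)$. Now choose $\Theta$ very close to the $\Theta_v$. By weak
approximation in the space of $r$-tuples of forms vanishing on $\Theta$, we
find a smooth complete intersection curve $Z\subset Y'$ over $k$ which contains
$\Theta$ and is very close to $D_v$ for all $v\in S$.

We may choose the tuple in any dense Zariski open subset. By Bertini's
irreducibility theorem \cite[Th\'eor\`eme~6.3]{jou}, applied to each cover
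defining $H$ over its field of constants, we may thus assume that these covers
pull back to irreducible covers of a dense open subset of $Z$. They define a
Hilbert subset which the projection $\nu:Z\to Y$ maps into~$H$.

The inverse function theorem gives $p'_{v,i}\in Z(K_{v,i})$ close to
$(p_{v,i},0)$. Put $y'=[\Theta^+]-[\Theta^-]$. In the relative Jacobian of the
family of smooth complete intersections, the $k_v$-point
$y'-\sum_im_{v,i}[p'_{v,i}]$ is close to the origin of the Jacobian of $D_v$.
Multiplication by $N\deg(Z)$ is \'etale, and this integer was fixed with $\mu$.
So this point is divisible by $N\deg(Z)$ in $\Pic^0_{Z/k}(k_v)$ if the
approximations are good enough. It is then divisible by $N$ in $\Pic(Z_v)$,
since $\deg(Z)$ kills the cokernel of $\Pic^0(Z_v)\to\Pic^0_{Z/k}(k_v)$.
\end{proof}

\subsection{Descending a law to the base}

The next proposition is modelled on Harari's treatment of fibrations with a
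section~\cite{har}. The role of the section is played by the variety~$Q$.

\begin{prop}\label{prop:higher}
Let $V$ be smooth, projective and irreducible, and let $h:V\to Y$ have a
geometrically irreducible generic fiber. Let $Y^0\subseteq Y$ be a dense open
subset over which $h$ is smooth, $V^0=h^{-1}(Y^0)$, and $B\subset\Br(V^0)$ a
finite subgroup. Suppose given a morphism $Q\to V$ such that $Q\to Y$ is smooth
and surjective with geometrically irreducible fibers, and such that the
pull-backs of the elements of $B$ extend to a smooth compactification of~$Q$.

Let $\phi$ be a law on $V$ whose restriction to $V_c$ is induced by an element
of $B+\Br(k(c))$ for all $c\in Y^0$ in an admissible set. Then
$\phi=[\beta]+h^*\psi$ for some $\beta\in\Br(V)$ and some law $\psi$ on~$Y$.
\end{prop}

\begin{proof}
Shrinking $Y^0$, we may assume that $V^0\to Y^0$ has a finite \'etale
multisection, of degree~$e$. Let $H\subseteq Y^0$, $\Sigma$, $(\sU_v)$ define
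the admissible set, and let $n\geq1$ kill $\phi$ and~$B$. Choose a finite set
$S_0$ containing the infinite places and the support of $\phi$, with the
following property. For $v\notin S_0$ and any finite extension $K/k_v$, the map
$Q(K)\to Y(K)$ is onto and $B$ vanishes on $Q(K)$. This is possible by the
Lang--Weil estimates and Hensel's lemma, as $Y$ is proper, and by our
assumption on~$B$.

By \cite[Th\'eor\`eme~2.1.1]{har}, an element of $B$ which is not in $\Br(V)$
takes a nonzero value on $V^0(k_v)$ for infinitely many $v$. Let
$S\supseteq S_0$ be a finite set which contains one such place outside $S_0$
for each of these elements, as well as the support of $[\beta]$ for each
$\beta\in B\cap\Br(V)$. We claim that $\phi$ vanishes on the kernel of
\begin{equation}\label{eq:u}
\prod_{v\in S}Z_0(V^0_v)\longrightarrow\mathrm{Hom}(B,\Q/\Z)\times
\mathrm{Coker}\Big(\CH_0(Y)\to\prod_{v\in S}\CH_{0,v}(Y)\Big).
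\end{equation}

Let $z=(z_v)_{v\in S}$ belong to the kernel. After adding norms at the infinite
places, we may assume that all the $h_*z_v$ are rationally equivalent to one
zero-cycle $y$ on $Y$. Write $z_v=\sum_im_{v,i}[x_{v,i}]$ with
$x_{v,i}\in V^0(K_{v,i})$. For $v\in\Sigma$, include a point of $\sU_v$ with
multiplicity~$0$. Apply Lemma~\ref{lem:move} to the points $h(x_{v,i})$, with
$N=en$. Let $Z^0=\nu^{-1}(Y^0)$ and let $h_Z:V_Z\to Z$ be a smooth projective
model of $V^0\times_YZ$, with a morphism to $V$. The variety $Q_Z=Q\times_YZ$
is smooth and surjective over $Z$, with geometrically irreducible fibers, and
it maps to $V_Z$ above $Z^0$. In particular, every fiber of $h_Z$ has a
component of multiplicity~$1$.

We define local cycles $z'_v$ on $V_Z$, supported above $Z^0$, such that
$h_{Z*}z'_v=y'$ in $\Pic(Z_v)$ for all $v$. For $v\in S$, lift $p'_{v,i}$ to a
point $x'_{v,i}\in V_Z(K_{v,i})$ whose image in $V$ is close to $x_{v,i}$.
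Thanks to the multisection, $y'-\sum_im_{v,i}[p'_{v,i}]$ is the image of $n$
times a cycle $u_v$ supported above $Z^0$. Put
$z'_v=\sum_im_{v,i}[x'_{v,i}]+nu_v$. Then $\phi_v$ and the elements of $B$ take
the same values on $z_v$ and on $z'_v$. For $v\notin S$, represent $y'$ by a
divisor on $Z^0$, lift it to a zero-cycle on $Q_Z\otimes_kk_v$, and let $z'_v$
be the image of this lift. Then $\phi_v$ and $B$ vanish on~$z'_v$.

Suppose that $\beta\in B$ and $\gamma\in\Br(k(Z))$ satisfy
$\beta+h_Z^*\gamma\in\Br(V_Z)$. Both this sum and $\beta$ are unramified on
$Q_Z$, hence so is $\gamma$. As the fibers of $Q_Z\to Z$ are geometrically
integral, it follows that $\gamma\in\Br(Z)$. Since $z'=(z'_v)$ is orthogonal to
$\beta$ and lies over the global class $y'$, it is orthogonal to
$\beta+h_Z^*\gamma$. Finally, $V_Z(k_v)$ meets the inverse image of $\sU_v$ for
$v\in\Sigma$, so $\nu$ maps an admissible set for $h_Z$ into the given one.
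Proposition~\ref{prop:curve}~(1) yields $\phi(z')=0$, that is, $\phi(z)=0$.

By the claim, $\phi$ is the pull-back of a homomorphism $(\beta,\psi)$ from the
target of~\eqref{eq:u} to $\Q/\Z$. As $en\psi=0$, the family $\psi$ is a law.
For $v\in S\setminus S_0$, evaluating on cycles which come from $Q$ shows that
$\psi_v=0$, so that $\beta$ vanishes on $V^0(k_v)$. By the choice of $S$, we
conclude that $\beta\in\Br(V)$ and that $\phi=[\beta]+h^*\psi$ at every place.
\end{proof}

\section{Zero-cycles with a prescribed Albanese image}\label{sec:P}

\begin{lem}\label{lem:H1}
Let $V$ be a smooth, projective, irreducible variety over an algebraically
closed field of characteristic~$0$. If $V\to\PP^1$ has a geometrically
irreducible generic fiber and no multiple fiber, the map
$H^1(V,\Q/\Z)\to H^1(V_\etabar,\Q/\Z)$ is injective.
\end{lem}

\begin{proof}
A class in the kernel comes from the function field of $\PP^1$. Its residue at
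a point is killed by the multiplicity of each component of the fiber, hence is
zero. Finally, $H^1(\PP^1,\Q/\Z)=0$.
\end{proof}

Let $f:X\to\PP^1_k$ satisfy (i)--(iii) of Theorem~\ref{th:main}, with $X$
projective and $\delta=\dim X_\eta\geq1$. Let $U\subseteq\PP^1_k$ be a dense
open subset over which $f$ is smooth. Let $\alb:X\to T$ be the Albanese
morphism, where $T$ is a torsor under $\Alb_X$. Suppose that it factors as
$X\to A\to T$, with $A$ smooth, projective and geometrically irreducible.

Let $F$ be a smooth fiber of $f$ over the complex numbers. By
Lemma~\ref{lem:H1}, the map $H_1(F,\Z)\to H_1(T,\Z)$ is onto. By (ii) and
(iii), both groups are free of the same rank. Hence
\begin{equation}\label{eq:H1}
H_1(F,\Z)\xrightarrow{\ \sim\ }H_1(T,\Z).
\end{equation}

\begin{prop}\label{prop:P}
There are a smooth, projective, geometrically irreducible variety $P$, a
morphism $p:P\to\PP^1\times A$, a dense open subset $P^0\subseteq P$ and a
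correspondence $\Gamma\subseteq P\times_{\PP^1}X$, finite and flat over $P^0$,
with the following properties.
\begin{enumerate}
\item The morphism $p$ induces a smooth surjection $P^0\to U\times A$ with
geometrically irreducible fibers.
\item There is a rational map $\sigma:X\dashrightarrow P^0$ over $\PP^1$ such
that $\Gamma_*\sigma_*-\mathrm{id}$ acts on Chow groups of zero-cycles as $f_*$
followed by a correspondence from $\PP^1$ to~$X$.
\item If $\Omega\supseteq k$ is algebraically closed and $a\in A(\Omega)$, the
generic fiber of $P^0_a\to\PP^1_\Omega$ has a point over the completion of
$\Omega(\PP^1)$ at any closed point.
\item The group $H^1(-,\Q/\Z)$ of the geometric generic fiber of $p$ vanishes.
\end{enumerate}
\end{prop}

\begin{proof}
Embed $X$ in a projective space and let $d$ be a large integer. Let $\mathbb E$
be the affine space of $(\delta-1)$-tuples of forms of degree $d$. Let
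$G\subseteq U\times\mathbb E$ be the open set of pairs which cut out a smooth
curve in the corresponding fiber of $f$. Let $\sC\to G$ be the family of these
curves and $g$ their genus. Fix a closed point $x_1$ of $X_\eta$ and an integer
$r\geq0$ such that $m=1+r\deg(x_1)$ exceeds $2g$.

The Albanese image of $x_1$ is a $k(\PP^1)$-point of a torsor under $\Alb_X$,
so it is constant. Thus $D\mapsto\alb(D)-r\,\alb(x_1)$ defines a morphism
$\Pic^m_{\sC/G}\to G\times T$. By the weak Lefschetz theorem
and~\eqref{eq:H1}, the first homology group of each curve surjects onto
$H_1(T,\Z)$. Hence this morphism is smooth and surjective with connected
geometric fibers. Put
\[
P^0=\Sym^m(\sC/G)\times_TA.
\]
As $\Sym^m(\sC/G)\to\Pic^m_{\sC/G}$ is a bundle of projective spaces, (1)
holds. Let $P$ be a smooth compactification of $P^0$ which maps to
$\PP^1\times A$, and let $\Gamma$ be the closure of the universal divisor.

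Let $x$ be the generic point of $X$. As $d$ is large, some curve of the family,
defined over $k(X)$, contains $x$ and $x_1$. The divisor $x+rx_1$ on this curve
and the image of $x$ in $A$ define a $k(X)$-point $\sigma$ of $P^0$. This
proves~(2).

For (3) and (4) we use the following remark. Let $K=\Omega((s))$, with $\Omega$
algebraically closed, and let $C$ be the curve given by a point of $G(K)$. The
group $\Alb_X(K)=\Alb_X(\Omega[[s]])$ is divisible. The map
$\Pic^0(C)\to\Alb_X(K)$ has a cokernel of finite exponent, by Poincar\'e's
reducibility theorem, so it is onto. By the Riemann--Roch theorem, we deduce:
\begin{itemize}
\item[$(**)$] if $C$ has a divisor of degree~$1$, every point of $T(K)$ is the
image of a point of $\Sym^m(C)(K)$.
\end{itemize}

Above $U$, assertion (3) follows from (1) and Hensel's lemma. At each of the
finitely many geometric points of $\PP^1\setminus U$, hypothesis~(i) provides a
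zero-cycle of degree~$1$ on $X_\eta$ over the completion $\bar k((s))$. As $d$
is large, it lies on a curve of the family, and $(**)$ gives~(3).

To prove (4), we may work over the complex numbers, with a fiber $F=X_t$ and a
point $a$ of $A$. Let $\chi$ be a class in $H^1(-,\Z/n)$ of a smooth
compactification of $P^0_{t,a}$. The morphism $P^0_{t,a}\to G_t$ is smooth and
proper with connected fibers. The first homology group of its fiber above a
curve $C$ is the kernel of $H_1(C,\Z)\to H_1(T,\Z)$. By~\eqref{eq:H1}, this is
\[
\mathrm{Van}=\mathrm{Ker}\big(H_1(C,\Z)\to H_1(F,\Z)\big).
\]
So $\chi$ induces a monodromy invariant homomorphism
$\chi':\mathrm{Van}\to\Z/n$. We claim that $\chi'=0$. If $\delta=1$, then
$\mathrm{Van}=0$. Otherwise, fix the first $\delta-2$ forms so that they cut
out a smooth surface, which has the same first homology group as $F$, and let
the last form vary. The group $\mathrm{Van}$ is generated by vanishing cycles,
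which are conjugate up to sign under monodromy \cite[Chapters~2 and~3]{voisin}.
Since $d$ is large, the linear system contains a curve with an ordinary cusp
and induces a versal deformation of it. This gives vanishing cycles
$\epsilon,\epsilon'$ with intersection number~$1$. The Picard--Lefschetz
transformation of $\epsilon$ sends $\epsilon'$ to $\epsilon'\pm\epsilon$. Hence
$\chi'(\epsilon)=0$, and the claim follows.

Thus $\chi$ comes from a class $\chi_0\in H^1(G_t,\Z/n)$. It remains to see
that $\chi_0$ is unramified along every irreducible divisor $\Delta$ of the
affine space $\mathbb E$. The incidence variety in $F\times\mathbb E$ is smooth
and irreducible, and it surjects onto $\mathbb E$. The projection is smooth
outside the locus where a $(\delta-1)\times\delta$ Jacobian matrix drops rank,
which has codimension~$2$. It is therefore smooth at some point above the
generic point of $\Delta$. So the generic curve has a point over the fraction
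field $K$ of the completed strict henselisation along $\Delta$. By~$(**)$, the
tautological $K$-point of $G_t$ lifts to $P^0_{t,a}$. The lift extends to a
point of the compactification with values in the valuation ring. Hence $\chi_0$
vanishes over $K$, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Preliminaries}

We keep the notation of Theorem~\ref{th:main}. In case~(a), let $A$ be the
normalisation of the image of the Albanese morphism. In case~(b), let $A$ be
the given variety. Hypothesis~(i) says that $X_\eta$ has a zero-cycle of
degree~$1$ over every completion of $\bar k(\PP^1)$. It is therefore a
birational invariant, as are the other hypotheses and $\cE$ (see
\cite[Remarques~1.1~(vi)]{wit}). So we may assume that $X$ and $A$ are
projective. We may also assume that $\dim X\geq2$.

\begin{lem}\label{lem:A}
In case~\textup{(a)} too, the variety $A$ satisfies $\cE$.
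\end{lem}

\begin{proof}
We may assume that $A$ is a curve, with Jacobian $J$. Let $X_b$ be a smooth
closed fiber which satisfies $\cE$. By~\eqref{eq:H1}, it dominates $A$. Let $Z$
be the normalisation of an integral curve in $X_b$ which is finite over $A$, of
degree~$e$. Let $z\in\widehat{\CH_{0,\A}(A)}$ be orthogonal to $\Br(A)$. Pull
it back to $Z$ and push it forward to $X_b$. The result is orthogonal to
$\Br(X_b)$, by the projection formula, so it comes from $\widehat{\CH_0(X_b)}$.
Hence $ez$ comes from $\widehat{\Pic(A)}$.

The group $\varprojlim_n\mathrm{Sel}_n(J)$ injects into
$\prod_v\widehat{J(k_v)}$ and is orthogonal to $H^1(k,J)$
\cite[Ch.~I, \S6]{milne}. By the above, its quotient by $\widehat{J(k)}$ is a
torsion group. This quotient is the Tate module of the Tate--Shafarevich group
of $J$, which is torsion-free. So it vanishes, and Saito's theorem applies.
\end{proof}

Let $\phi$ be an $\ell$-primary law on $X$. By Proposition~\ref{prop:laws}, we
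must show that it is a Brauer law. Let $P$, $P^0$, $p$, $\Gamma$, $\sigma$ be
given by Proposition~\ref{prop:P}, and put $\phi'=\Gamma^*\phi$. The law
$\sigma^*\phi'-\phi$ is pulled back from $\PP^1_k$, which satisfies $\cE$. It
is thus enough to show that $\phi'$ is a Brauer law.

Let $h:P\to A$ be the second projection. Choose a dense open subset
$A^0\subseteq A$ over which $h$ is smooth. Choose a dense open subset
$W\subseteq U\times A^0$ over which $p$ is smooth, $\Gamma$ is flat and $P^0$
is dense in the fibers. After shrinking $A^0$, we may assume that $W\to A^0$ is
onto. For $a\in A^0$, every fiber of $p_a:P_a\to\PP^1_{k(a)}$ has a component
of multiplicity~$1$, by Proposition~\ref{prop:P}~(3). By
Proposition~\ref{prop:P}~(4) and Lemma~\ref{lem:H1}, the geometric fibers of
$p$ over $W$ and of $h$ over $A^0$ have trivial $H^1(-,\Q/\Z)$.

For $w\in W$, let $X_w$ be the pull-back of $X$ by $w\to\PP^1$. The
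correspondence $\Gamma$ induces maps $\Gamma^*:\sH(f)\to\sH(p)$ and
$\Gamma_w^*:H^2(X_w,\Lambda)\to H^2(P_w,\Lambda)$, compatibly with geometric
images.

\subsection{The classes arising from the fibers of \texorpdfstring{$f$}{f}}

If $\dim A\leq1$, put $\Sigma=\varnothing$ and $\mathscr B_1=\sH(f)$.

If $\dim A\geq2$, we are in case~(b). Let $\Sigma$ be the set of all real
places. By weak approximation, choose $t_0\in U(k)$ such that
$\{t_0\}\times A$ meets $W$ and $X_{t_0}(k_v)\neq\varnothing$ for $v\in\Sigma$.
Let $I_v$ be the connected component of $t_0$ in $U(k_v)$, and let $\sU_v$ be
the set of points of $P^0(k_v)$ above $I_v$. The points of $X(k_v)$ above $I_v$
are Zariski dense, so applying $\sigma$ shows that $\sU_v\neq\varnothing$. Let
$\mathscr B_1\subseteq\sH(f)$ be the subgroup of classes whose value at $t_0$
is the geometric image of an element of $H^2(X_{t_0},\Lambda)$.

\begin{lem}\label{lem:B1}
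There is a Hilbert subset $H\subseteq U$ with the following property. If a
closed point $b\in H$ has a $k_v$-point in $I_v$ for every $v\in\Sigma$, the
restriction of $\phi$ to $X_b$ is of type~$\mathscr B_1$.
\end{lem}

\begin{proof}
Intersect the Hilbert subset of Theorem~\ref{th:main} with the one given by
Lemma~\ref{lem:frattini} for $f$. By Proposition~\ref{prop:laws}, the
restriction of $\phi$ to $X_b$ is induced by a class of $H^2(X_b,\Lambda)$. Its
geometric image is the value at $b$ of some $\kappa\in\sH(f)$. We must show
that $\kappa\in\mathscr B_1$, and may assume that $\dim A\geq2$.

As $H^3(k,\Lambda)=0$, the only obstruction is the Hochschild--Serre
differential
\[
d_2(\kappa(t_0))\in H^2\big(k,H^1(X_{\bar t_0},\Lambda)\big).
\]
By~\eqref{eq:H1}, the coefficient module is the $\ell$-primary torsion subgroup
of the Picard variety of $X$. For any abelian variety $J$ over $k$, the map
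$H^2(k,J)\to\prod_{v\text{ real}}H^2(k_v,J)$ is injective (see
\cite[Ch.~I, Theorem~6.26~(c)]{milne} or \cite[Theorem~1.5]{jannsen}). It is
therefore enough to show that the obstruction vanishes at each real place~$v$.

For $t\in I_v$, the cohomology of $X_t$ is the equivariant cohomology of its
complex points. By Ehresmann's theorem, the family of these manifolds with
involution is trivial along any path in $I_v$. So the vanishing of
$d_2(\kappa(t))$ over $k_v$ does not depend on $t\in I_v$. It holds when $t$ is
a $k_v$-point of~$b$.
\end{proof}

\subsection{The fibrations over the projective line}

Let $\mathscr B_2\subseteq\sH(h)$ be the inverse image of
$\Gamma^*\mathscr B_1$ by the restriction map $\sH(h)\to\sH(p)$.

\begin{lem}\label{lem:B2}
For all $a$ in an admissible set for $h$, the restriction of $\phi'$ to $P_a$
is of type~$\mathscr B_2$.
\end{lem}

\begin{proof}
Let $k_1,\dots,k_s$ be the fields of constants of the covers which define $H$.
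Let $H_A\subseteq A^0$ be the intersection of the Hilbert subset given by
Lemma~\ref{lem:frattini} for $h$ with the one defined by the covers
$A^0\otimes_kk_i$. Let $a$ belong to the admissible set defined by $H_A$,
$\Sigma$, $(\sU_v)$, and put $L=k(a)$.

The covers defining $H$ remain irreducible over $L$. They define a Hilbert
subset $H_L\subseteq W_a$ which maps into $H$. For each $v\in\Sigma$, the field
$L$ has a real place above $v$ at which $P_a$ meets $\sU_v$. These data define
an admissible set for $p_a$. Let $c$ belong to it. Its image $b$ in $\PP^1_k$
satisfies the conditions of Lemma~\ref{lem:B1}. Extending scalars from $k(b)$
to the residue field of $c$ and applying $\Gamma_c^*$, we see that the
restriction of $\phi'$ to $p_a^{-1}(c)$ is of type $\Gamma^*\mathscr B_1$.

Apply Corollary~\ref{cor:curve} to $p_a$, over $L$. As every law on $\PP^1_L$
comes from $\Br(L)$, the restriction of $\phi'$ to $P_a$ is induced by a class
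$\xi\in H^2(P_a,\Lambda)$ whose image in $\sH(p_a)$ lies in
$\Gamma^*\mathscr B_1$. Since $a\in H_A$, the geometric image of $\xi$ is the
value at $a$ of some $\kappa\in\sH(h)$. The map $\sH(p)\to\sH(p_a)$ is
injective, so $\kappa\in\mathscr B_2$.
\end{proof}

\subsection{The fibration over \texorpdfstring{$A$}{A}}

If $A$ is a point, Lemma~\ref{lem:B2} says that $\phi'$ is a Brauer law. If $A$
is a curve, every fiber of $h$ has a component of multiplicity~$1$, by
Proposition~\ref{prop:P}~(1). Corollary~\ref{cor:curve} then gives
$\phi'=[\xi]+h^*\psi$, and $\psi$ is a Brauer law because $A$ satisfies $\cE$.

Suppose finally that $\dim A\geq2$. Let $Q$ be the fiber of $P^0$ above $t_0$.
It is smooth and surjective over $A$, with geometrically irreducible fibers.
Let $\alpha$ be the generic point of $A$ and let $w=(t_0,\alpha)\in W$. Then
$P_w$ is a closed subvariety of $P_\alpha$ with function field $k(Q)$. Neither
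$P_\alpha$ nor $P_w$ has geometric cohomology in degree~$1$. For $F=P_\alpha$
and $F=P_w$, we therefore have exact sequences, compatible with restriction:
\begin{equation}\label{eq:HS}
H^2(k(A),\Lambda)\to H^2(F,\Lambda)\to
H^2(\bar F,\Lambda)^{\mathrm{Gal}(\bar\alpha/\alpha)}
\xrightarrow{\ d_3\ }H^3(k(A),\Lambda).
\end{equation}

Let $\kappa\in\mathscr B_2$. By the definitions of $\mathscr B_2$ and
$\mathscr B_1$, its restriction to $P_{\bar w}$ is the geometric image of
$\Gamma_w^*\xi_0$ for some $\xi_0\in H^2(X_{t_0},\Lambda)$. By~\eqref{eq:HS},
we have $d_3\kappa=0$, so $\kappa$ lifts to
$\xi_\kappa\in H^2(P_\alpha,\Lambda)$. By~\eqref{eq:HS} again, we can modify
$\xi_\kappa$ by an element of $H^2(k(A),\Lambda)$ so that its restriction to
$P_w$ equals $\Gamma_w^*\xi_0$. The image of $\xi_\kappa$ in $\Br(k(Q))$ then
extends to a smooth compactification of $Q$, as it is the pull-back of a class
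of $\Br(X_{t_0})$ by a correspondence between smooth projective varieties.

Let $B$ be the finite group which Proposition~\ref{prop:finite} attaches to the
classes $\xi_\kappa$. By Lemma~\ref{lem:B2}, the hypotheses of
Proposition~\ref{prop:higher} hold for $h$, $B$, $Q$ and $\phi'$. Thus
$\phi'=[\beta]+h^*\psi$ with $\beta\in\Br(P)$ and $\psi$ a law on $A$. Since
$A$ satisfies $\cE$, the law $\psi$ is a Brauer law, and so is $\phi'$. This
completes the proof of Theorem~\ref{th:main}.\qed

\end{document}
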